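\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{On cubic divisor sums with little or no averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} For fixed shifts we show that the triple correlation of the divisor function is asymptotically at least $26/27$ of its conjectured main term. We also evaluate, with a power saving, the divisor sum over a monic irreducible binary cubic form in which one variable is barely longer than the cube root of the other.
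\end{abstract}

\maketitle

\section{Introduction}

The correlation of two divisor functions has been known asymptotically since Ingham, and Walsh \cite{Wa} has recently found the leading term for every pair $\tau_k$, $\tau_\ell$. Much less is known for three factors. Fix distinct integers $h_1,h_2,h_3\geq 0$ and put
$$D(N)=\sum_{n\leq N}\tau(n+h_1)\tau(n+h_2)\tau(n+h_3).$$
Let $\varrho(a_1,a_2,a_3)$ be the density of the integers $n$ with $a_i\mid n+h_i$ for all $i$. One expects that
\begin{equation}\label{conj}
D(N)\sim \mathfrak{S}N(\log N)^3,\qquad \mathfrak{S}=\prod_p\Bigl(1-\frac1p\Bigr)^3\sum_{\nu_1,\nu_2,\nu_3\geq 0}\varrho(p^{\nu_1},p^{\nu_2},p^{\nu_3}).
\end{equation}
For the shifts $0,h,2h$ this is a conjecture of Browning \cite{Br}. Misra, Murty and Saha \cite{MMS} rederived the constant and gave an explicit lower bound of the right order.

There is no triple of shifts for which \eqref{conj} is known. It does hold on average over $h\leq H$: for $H\geq N^{3/4+\eps}$ by \cite{Br}, for $H\geq N^{1/3+\eps}$ with a power saving by Blomer \cite{Bl}, and for $H\geq N^{\eps}$ without a power saving by Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen \cite{MRSTT}. These results say nothing about an individual shift, and their proofs use the fact that the cubic polynomial splits. This paper addresses both restrictions, beginning with the first.

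\begin{cor}\label{cor1} For any fixed distinct $h_1,h_2,h_3\geq 0$ we have
$$\liminf_{N\to\infty}\frac{D(N)}{\mathfrak{S}N(\log N)^3}\geq \frac{26}{27}.$$
\end{cor}

This falls short of \eqref{conj}, and we prove no matching upper bound. The missing $1/27$ is the expected share of those triples of divisors in which all three lie between $N^{1/3}$ and $N^{2/3}$. For comparison, the elementary range $a_1a_2a_3\leq N$ in the hyperbola method accounts for $5/6$ of the main term.\\

The corollary comes from an asymptotic formula in which the combined modulus may be almost as large as $N^{4/3}$. Let $\tau(m;Y)$ be the number of divisors of $m$ not exceeding $Y$.

\begin{theorem}\label{thm2} Let $\eta>0$ and $1\leq Y_1,Y_2\leq N^{1/2-\eta}$. Then
$$\sum_{q\leq N^{1/3-\eta}}\Bigl|\sum_{\substack{n\leq N\\ q\mid n+h_3}}\tau(n+h_1;Y_1)\tau(n+h_2;Y_2)-N\sum_{a\leq Y_1}\sum_{c\leq Y_2}\varrho(a,c,q)\Bigr|\ll N^{1-\eta/50}.$$
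\end{theorem}

The closest earlier result is due to Grimmelt and Merikoski \cite{GM}. Using spectral theory they treat $\tau(n)\tau(n+h)$ in progressions to individual squarefree moduli. They reach the exponent $1/3$ under Selberg's eigenvalue conjecture, and $25/89=0.2808\ldots$ unconditionally.

Our proof is unconditional and uses no automorphic forms. We share with \cite{GM} the passage to matrices and the use of the subgroup that is diagonal modulo $q$. We then write each matrix as a product of two of equal size, as Bourgain and Kontorovich \cite{BK} do for thin groups. The resulting bilinear form is bounded by Weil's theorem and a matrix count of the type used by Sarnak and Xue \cite{SX}.\\

We turn to cubics that do not factor. Let $\theta$ be an algebraic integer of degree 3, let $K=\mathbb{Q}(\theta)$, and let $F(x,y)=\Nm(x+y\theta)$, for instance $F=x^3+2y^3$. Let $\rho_F(d)$ be the number of zeros of $F$ in $(\Z/d\Z)^2$, and define $r_{-1}>0$ and $r_0$ by
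\begin{equation}\label{laurent}
\sum_{d}\rho_F(d)d^{-2-s}=\frac{r_{-1}}{s}+r_0+O(|s|).
\end{equation}

\begin{theorem}\label{thm3} Let $V,W$ be smooth functions supported in $[1,2]$. For every $\eta>0$ there is $\delta>0$ such that, for $N^{1/3+\eta}\leq H\leq N^{1-\eta}$,
\begin{multline*}
\sum_{n,h}V\Bigl(\frac nN\Bigr)W\Bigl(\frac hH\Bigr)\tau(F(n,h))\\
=\iint V\Bigl(\frac xN\Bigr)W\Bigl(\frac yH\Bigr)(3r_{-1}\log x+2r_0)\,dx\,dy+O(HN^{1-\delta}).
\end{multline*}
\end{theorem}

The lattice point method of Greaves \cite{Gr} and Daniel \cite{Da} needs at least as many terms as the square root of their size, which here means $H\geq N^{1/2}$. The same density governs quadratic polynomials in one variable and binary quartic forms \cite{Da,LP}. Blomer \cite{Bl} passed this threshold for a product of linear forms. To our knowledge, Theorem \ref{thm3} is the first result to pass it for an irreducible polynomial.

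The decomposition into holomorphic cusp forms used in \cite{Bl} is not available here. We detect the equation $\alpha\beta\in\Z+\Z\theta$ with the delta symbol of \cite{DFI} and apply Poisson summation in $K$; see \cite{LP} for a related use of these tools. Since the region is thin, moduli up to $H^{1/2}$ suffice, as in Munshi's conductor lowering \cite{Mu}. The dual variables then lie at essentially bounded distance from a quadratic cone, where they can be counted trivially.\\

Throughout, $\eps>0$ is arbitrarily small and may change from line to line, and $N$ is large. Implied constants may depend on $\eps$, $\eta$, the shifts, $\theta$, $V$ and $W$.

\section{Auxiliary results}

The first two lemmas serve Theorem \ref{thm2}. Let $q$ be odd and squarefree, and let $t$ be a residue class with $(t(t-1),q)=1$. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in{\rm GL}_2(\Z/q\Z)$ put
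\begin{equation}\label{deff}
f_q(g)=\prod_{p\mid q}\bigl(\one_{ad\equiv t\det g\ ({\rm mod}\ p)}-\varpi_p\bigr),\qquad \varpi_p=\frac{p-1}{p(p+1)}.
\end{equation}
This function is invariant on both sides under the diagonal subgroup $T$. The character sums in the next proof are of Legendre and Soto-Andrade type, cf.\ \cite{Ka}.

\begin{lemma}\label{local} For all functions $u$ on $T\backslash {\rm GL}_2(\Z/q\Z)$ and $v$ on ${\rm GL}_2(\Z/q\Z)/T$ we have
$$\sum_{x,y}u(x)v(y)f_q(xy)\ll q^{1/2+\eps}\|u\|_2\|v\|_2.$$
\end{lemma}

\textbf{Proof.} The matrix $(f_q(xy))$ is a tensor product over $p\mid q$. It therefore suffices to bound its norm by $O(p^{1/2})$ when $q=p\geq 7$ is prime.

We work in $G={\rm PGL}_2(\F_p)$. The set $ad=t\det g$ is the double coset $Tg_0T$ with $g_0=\left(\begin{smallmatrix}1&1\\t-1&t\end{smallmatrix}\right)$, and it has $(p-1)^2=\varpi_p|G|$ elements. The operator on $\ell^2(T\backslash G)$ with kernel $\one_{Tg_0T}(xy^{-1})$ is $(p-1)\Pi g_0\Pi$, where $G$ acts by left translation and $\Pi$ is the projection onto $T$-invariant vectors. Subtracting $\varpi_p$ removes the trivial representation. So we must show that
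\begin{equation}\label{spher}
(p-1)\|\Pi\sigma(g_0)\Pi\|\ll p^{1/2}
\end{equation}
for each non-trivial irreducible representation $\sigma$.

The Steinberg representation consists of the functions of mean zero on $\mathbb{P}^1(\F_p)$. Its $T$-invariants are spanned by the nearly orthonormal vectors $\one_0-\frac1{p+1}$ and $\one_\infty-\frac1{p+1}$. Since $g_0$ moves $\{0,\infty\}$ off itself, all four matrix coefficients are $O(1/p)$, and \eqref{spher} follows.

Every other $\sigma\neq 1$ is contained in a principal series or cuspidal representation attached to a non-trivial character $\omega$ of $E^\times/\F_p^\times$, where $E=\F_p\times\F_p$ or $E=\F_{p^2}$ respectively \cite[\S5.2]{FH}. This representation has dimension $p\pm1$. Its character at a non-scalar $g$ is $\pm\sum_z\omega(z)$, summed over $z\in E$ with $\Tr z=\Tr g$ and $\Nm z=\det g$. Averaging the character over $T$ shows that $\Pi$ has rank one, so the norm in \eqref{spher} is the modulus of a trace. The matrix $\diag(y,1)g_0$ has trace $y+t$ and determinant $y$. Hence the left side of \eqref{spher} is at most
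$$\Bigl|\sum_{\Nm(z-1)=1-t}\omega(z)\Bigr|,$$
where $\omega$ is extended by zero.

Choose $z_0$ of norm $1-t$ with $1+z_0\in E^\times$, and choose $\xi\in E^\times$ of trace zero. With one exception, the points of summation are
$$z=1+z_0\frac{x+\xi}{x-\xi}=(1+z_0)\frac{x-\zeta}{x-\xi},\qquad \zeta=\xi\frac{1-z_0}{1+z_0},$$
where $x\in\F_p$ and $x-\xi\in E^\times$. Both $\zeta+\xi$ and $\zeta-\xi$ are invertible, so the characteristic polynomials of $\zeta$ and $\xi$ are coprime. As $\F_p[\xi]=E$, the map $\chi(P)=\omega(P(\zeta))\bar\omega(P(\xi))$ is a non-principal Dirichlet character on $\F_p[X]$ modulo their product, which has degree 4. Weil's Riemann hypothesis for $L(s,\chi)$ (see \cite{Ro}) gives $|\sum_x\chi(X-x)|\leq 3p^{1/2}$. This proves \eqref{spher}. \qed

\begin{lemma}\label{count} Fix an integer $\Delta\geq1$ and let $(q,\Delta)=1$. Let $\Gamma_q$ be the set of $\gamma\in{\rm SL}_2(\mathbb{Q})$ such that $\Delta\gamma$ is integral and diagonal modulo $q$. For $\rho>0$, let $\gamma^\rho$ be obtained by multiplying the two off-diagonal entries of $\gamma$ by $\rho$ and $\rho^{-1}$. Then for $U\geq 2$,
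$$\sum_{\substack{\gamma\in\Gamma_q\\ \|\gamma^\rho\|\ll U}}\frac{1}{\|\gamma^\rho\|}\ll U^\eps\Bigl(1+\frac U{q^2}+\frac{\rho+\rho^{-1}}{q}\Bigr).$$
\end{lemma}

\textbf{Proof.} We count $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $\|\gamma^\rho\|\leq Y$, where $Y\geq1$. If $abcd\neq0$, there are $O(Y^2/q^2)$ values of $bc$, and each gives $O(Y^\eps)$ matrices. If $ad=0$, then $bc=-1$, so $q=1$ and there are $O(Y)$ matrices. If $bc=0$, then $ad=1$, and there are $O(1+Y(\rho+\rho^{-1})/q)$ matrices. Now sum over dyadic $Y$. \qed\\

The next two lemmas serve Theorem \ref{thm3}. For a non-zero integral ideal $\mathfrak b$ of $K$, let $\Lambda(\mathfrak b)=\{(n,h)\in\Z^2: n+h\theta\in\mathfrak b\}$. The following estimate is the argument of \cite{Gr,Da} carried out in a thin box.

\begin{lemma}\label{typeI} Let $1\leq H\leq N$, and let $\mathcal A$ be a set of at most $D\leq N^2$ such ideals. Then
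\begin{multline*}
\sum_{\mathfrak b\in\mathcal A}\sup_w\Bigl|\sum_{(n,h)\in\Lambda(\mathfrak b)}w\Bigl(\frac nN,\frac hH\Bigr)-\frac{NH}{[\Z^2:\Lambda(\mathfrak b)]}\iint w\Bigr|\\
\ll N^\eps\bigl(D+N+(DNH)^{1/2}\bigr).
\end{multline*}
Here $w$ runs over the smooth functions supported in $[0,4]^2$ whose derivatives of order at most $2$ are bounded by $1$.
\end{lemma}

\textbf{Proof.} Let $\lambda(\mathfrak b)\geq 1/N$ be the least value of $\max(|n|/N,|h|/H)$ on $\Lambda(\mathfrak b)\setminus\{0\}$. By the usual lattice point estimate, the term $\mathfrak b$ is $O(1+1/\lambda(\mathfrak b))$. Put $\lambda_0=(D/NH)^{1/2}$. The ideals with $\lambda(\mathfrak b)>\lambda_0$ contribute $O(D+D/\lambda_0)$. For $1/N\leq\lambda\leq\lambda_0$, the divisor bound in $K$ shows that $O(N^\eps\lambda N(\lambda H+1))$ ideals have $\lambda(\mathfrak b)\leq\lambda$. Summing over dyadic $\lambda$ completes the proof. \qed\\

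Let $\mathcal O=\Z[\theta]$ and $K_\infty=K\otimes\R$. For $x\in K_\infty$, let $|x|$ be the largest modulus of a conjugate of $x$.

\begin{lemma}\label{cone} Let $M>0$ and $E,Y\geq1$. Let $\mathcal C$ be the set of non-zero $\mu\in\mathcal O$ with $|\mu|\leq M$ such that $|\mu-(u+v\theta)^2|\leq E$ for some $u,v\in\R$ with $|v|\leq Y$. Then
$$\sum_{\mu\in\mathcal C}|\Nm\mu|^{-1/4}\ll E^{6}M^{3/4+\eps}Y.$$
\end{lemma}

\textbf{Proof.} We may assume $M\gg1$. Attach one pair $(u,v)$ to each $\mu$, and let $C_0$ be a large constant. The pairs with $|u|+|v|\leq C_0E$ account for $O(E^6)$ elements. It remains to treat a dyadic range $|u|+|v|\asymp B$ with $C_0E\leq B\ll M^{1/2}$.

The part of this range inside a strip of width $w\geq1$ is covered by $O(B^3w)$ squares of side $1/B$. On each square, $(u+v\theta)^2$ varies by $O(1)$. So such a strip accounts for $O(E^3B^3w)$ elements $\mu$.

Let $w_0$ be the least modulus of a conjugate of $u+v\theta$, and let $c_0>0$ be a small constant. If $w_0\geq c_0B$, then $|\Nm\mu|\gg B^6$. Using the strip $|v|\leq Y$, these terms contribute $O(E^3B^{3/2}Y)$.

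If $w_0<c_0B$, the minimum is attained at a real embedding, and the other two conjugates are $\gg B$. Moreover $|v|\gg B$, so that $Y\gg B$. The terms with $w\leq w_0\leq2w$, where $w\geq 2E$, have $|\Nm\mu|\gg B^4w^2$ and contribute $O(E^3B^2w^{1/2})$. Over dyadic $w\ll B$ this sums to $O(E^3B^{5/2})$.

There remain $O(E^4B^3)$ elements with $w_0\leq2E$. Each integer is the norm of $O(B^\eps)$ of them, so they contribute $O(B^\eps(E^4B^3)^{3/4})$. In every case the contribution is $O(E^3B^{3/2}Y)$, and the lemma follows. \qed

\section{Proof of Theorem \ref{thm2}}

By symmetry we may assume $\Delta=h_1-h_2>0$. Put $\Delta_0=2\prod_{i<j}|h_i-h_j|$. For squarefree $q$ coprime to $\Delta_0$ let
$$f_q(n)=\prod_{p\mid q}(\one_{p\mid n+h_3}-\varpi_p).$$
The main work is the following estimate.

\begin{lemma}\label{bilinear} Let $X$ be large, $1/2\leq A,C\leq X^{1/2}$ and $P\geq1$. Let $\Phi$ be a smooth function supported in $[1,2]^3$ whose derivatives of order $k$ are $O_k(P^k)$. Let $L\geq 1$ be an integer, and let $q\leq X$ be squarefree and coprime to $L\Delta_0$. Then
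\begin{multline*}
\sum_{\substack{a\mid n+h_1,\ c\mid n+h_2\\ L\mid n+h_3}}\Phi\Bigl(\frac aA,\frac cC,\frac nX\Bigr)f_q(n)\\
\ll P^6L^3X^\eps(qX)^{1/2}\Bigl(1+\frac{X^{1/2}}{q^2}+\frac X{ACq}\Bigr).
\end{multline*}
\end{lemma}

\textbf{Proof.} Write $n+h_1=ad$ and $n+h_2=bc$. The sum then runs over the integer matrices $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of determinant $\Delta$. The weight $f_q(n)$ is the function \eqref{deff} with $t\equiv(h_1-h_3)/\Delta$, and $t(t-1)$ is coprime to $q$. The condition $L\mid n+h_3$ is a function $\phi(g)$ of $g$ modulo $L$. These matrices form finitely many cosets $\Gamma\sigma$, where $\Gamma={\rm SL}_2(\Z)$, and we fix one of them.

We first balance the entries. Put $U=X^{1/2}$, $\rho_1=A/C$, $\rho_2=AC/X$ and $D_i=\diag(\rho_i^{1/2},\rho_i^{-1/2})$. Since $A,C\leq U$, we have
\begin{equation}\label{skew}
\rho_i^{\pm1}\leq X/(AC)\qquad(i=1,2).
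\end{equation}
Write $g=\Delta^{1/2}D_1g'D_2$. Then $g'\in G={\rm SL}_2(\R)$ has positive entries of size $U$. On the part of $G$ with positive upper left entry we use the coordinates
$$[s,u,v]=\begin{pmatrix}1&0\\s&1\end{pmatrix}\begin{pmatrix}u&0\\0&1/u\end{pmatrix}\begin{pmatrix}1&v\\0&1\end{pmatrix},$$
in which the Haar measure is $u\,du\,ds\,dv$. The weight $\Phi$ becomes a function $\tilde\Phi(g')$. In the variables $(s,u/U,v)$ it has fixed compact support in $(0,\infty)^3$ and derivatives $O_k(P^k)$.

Next we factor $g'$. For $y=[s_1,u_1,v_1]$ and $z=[s_2,u_2,v_2]$ with $\kappa=1+v_1s_2>0$, a direct calculation gives
\begin{equation}\label{product}
yz=\Bigl[s_1+\frac{s_2}{\kappa u_1^2},\ \kappa u_1u_2,\ v_2+\frac{v_1}{\kappa u_2^2}\Bigr].
\end{equation}
Define $\mathcal K(y,z)=\kappa^2\tilde\Phi(yz)$ if $y,z$ have this form with $v_1,s_2\in[0,1]$ and $0\leq\log(u_2/U^{1/2})\leq 1$. Put $\mathcal K(y,z)=0$ otherwise. For fixed $g'=yz$, the factorizations are parametrized by $(v_1,s_2,u_2)$, and \eqref{product} gives $dz=\kappa^{-2}\,dv_1\,ds_2\,du_2/u_2$. Therefore
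$$\tilde\Phi(g')=\int_G\mathcal K(g'z^{-1},z)\,dz.$$
Put $\tilde\sigma=\Delta^{-1/2}\sigma$. We substitute $z=x^{-1}\tilde\sigma D_2^{-1}$ and fold the $x$-integral to a fundamental domain $\mathcal F$ for $\Gamma\backslash G$. The sum over our coset becomes
\begin{equation}\label{folded}
\int_{\mathcal F}\sum_{\gamma_1,\gamma_2\in\Gamma}\mathcal K\bigl(D_1^{-1}\gamma_1x,\ x^{-1}\gamma_2^{-1}\tilde\sigma D_2^{-1}\bigr)\,(\phi f_q)(\gamma_1\gamma_2^{-1}\sigma)\,dx.
\end{equation}

The kernel $\mathcal K$ is supported in $\mathcal B\times\mathcal B$, where
$$\mathcal B=\{[s,u,v]: |s|,|v|\ll1,\ u\asymp U^{1/2}\}.$$
By \eqref{product}, $\kappa^2\tilde\Phi(yz)$ has derivatives $O_k(P^k)$ in the six variables $s_i$, $u_i/U^{1/2}$, $v_i$ near the support of $\mathcal K$. Each of the sharp conditions involves only $y$ or only $z$. Fourier inversion therefore writes $\mathcal K$ as an integral, of total mass $O(P^6)$, of products $\mathcal K_1(y)\mathcal K_2(z)$ with $|\mathcal K_i|\leq\one_{\mathcal B}$. We also split $\gamma_2$ into at most $L^3$ classes modulo $L$, after which $\phi$ depends only on $\gamma_1$.

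Now apply Lemma \ref{local} for each $x$, followed by the Cauchy--Schwarz inequality in $x$. This bounds \eqref{folded} by
\begin{equation}\label{aftercs}
\ll P^6L^3q^{1/2+\eps}\Bigl(\int_{\mathcal F}\mathcal N_1(x)\,dx\Bigr)^{1/2}\Bigl(\int_{\mathcal F}\mathcal N_2(x)\,dx\Bigr)^{1/2}.
\end{equation}
Here $\mathcal N_1(x)$ counts the pairs $\gamma_1,\gamma_1'\in\Gamma$ that both put the first argument of $\mathcal K$ in $\mathcal B$ and satisfy $\gamma_1'\gamma_1^{-1}\in\Gamma_q$. Likewise, $\mathcal N_2(x)$ counts the pairs $\gamma_2,\gamma_2'$ that both put the second argument in $\mathcal B$ and satisfy $\sigma^{-1}\gamma_2(\gamma_2')^{-1}\sigma\in\Gamma_q$. Unfolding gives
$$\int_{\mathcal F}\mathcal N_1(x)\,dx\leq\sum_{\gamma\in\Gamma_q}{\rm vol}\{y\in\mathcal B: D_1^{-1}\gamma D_1y\in\mathcal B\}.$$
The same holds for $\mathcal N_2$, with right multiplication by $D_2\gamma D_2^{-1}$.

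The elements of $\mathcal B$ and their inverses have norm $O(U^{1/2})$. So if $y$ and $ky$ both lie in $\mathcal B$ for some $k\in G$, then $\|k\|\ll U$. The first column $\mathbf y$ of $y$ then satisfies $|\mathbf y|,|k\mathbf y|\ll U^{1/2}$, which confines it to a set of area $O(U/\|k\|)$. Since the Haar measure equals $d\mathbf y\,dv$, the volume is $O(U/\|k\|)$. For right multiplication we use the first row instead. Lemma \ref{count} and \eqref{skew} now give
$$\int_{\mathcal F}\mathcal N_i(x)\,dx\ll U^{1+\eps}\Bigl(1+\frac U{q^2}+\frac X{ACq}\Bigr)\qquad(i=1,2).$$
Inserting this in \eqref{aftercs} proves the lemma. \qed\\

We deduce Theorem \ref{thm2}. We may assume that $Y_1,Y_2$ are integers, and we put $R=N^{\eta/24}$. Note that
\begin{equation}\label{rhobound}
\varrho(a_1,a_2,a_3)\ll(a_1a_2a_3)^{-1},
\end{equation}
because the density vanishes unless $(a_i,a_j)\mid h_i-h_j$ for all $i\neq j$.

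Write $q=Lq'$, where $q'$ is the product of the primes $p\nmid\Delta_0$ that divide $q$ exactly once. There are $O(x^{1/2})$ possible values $L\leq x$. By \eqref{rhobound} and the divisor bound, each $q$ contributes $O(N^{1+\eps}/q)$. So the moduli with $L>R$ contribute $O(N^{1+\eps}R^{-1/2})$.

For $L\leq R$ we expand
$$\one_{q'\mid n+h_3}=\sum_{q_0q_1=q'}f_{q_0}(n)\prod_{p\mid q_1}\varpi_p,$$
and note that the product is at most $1/q_1$. Let $\psi_{a,c}(n)$ be $f_{q_0}(n)$ times the indicator of the conditions $a\mid n+h_1$, $c\mid n+h_2$, $L\mid n+h_3$. Let $m(a,c)$ be the mean value of this periodic function. It suffices to prove
\begin{equation}\label{goal}
\sum_{a\leq Y_1}\sum_{c\leq Y_2}\Bigl(\sum_{n\leq N}\psi_{a,c}(n)-Nm(a,c)\Bigr)\ll\frac{N^{1+\eps}}{Rq_0}
\end{equation}
for $q_0\leq N^{1/3-\eta}$. Indeed, summing over $q_0$, $q_1$ and $L$ then gives $O(N^{1+\eps}R^{-1/2})$, which is $O(N^{1-\eta/50})$.

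The function $\psi_{a,c}$ is a combination, with bounded coefficients, of $O(N^\eps)$ indicators of progressions. Hence, for all $x\geq0$,
\begin{equation}\label{easy}
\sum_{n\leq x}\psi_{a,c}(n)=x\,m(a,c)+O(N^\eps).
\end{equation}
As $Y_1Y_2\leq N^{1-2\eta}$, this proves \eqref{goal} for $q_0\leq N^\eta$.

Now let $q_0>N^\eta$. The Chinese remainder theorem gives
$$m(a,c)=\varrho(a,c,L)\prod_{p\mid q_0}\Bigl(\frac{\one_{p\nmid ac}}p-\varpi_p\Bigr)\ll\frac{N^\eps(ac,q_0)}{ac\,q_0^2}.$$
Thus $N\sum_{a,c\leq N}|m(a,c)|\ll N^{1+\eps}q_0^{-2}$, which is admissible. It remains to bound the sum of $\psi_{a,c}(n)$.

We replace the conditions $a\leq Y_1$, $c\leq Y_2$, $n\leq N$ by smooth cutoffs that equal 1 on these ranges and vanish beyond $1+1/R$ times their endpoints. We also remove the terms $n\leq N/R$ smoothly. To estimate the change, use
$$|f_{q_0}(n)|\leq\sum_{e\mid q_0}\frac e{q_0}\one_{e\mid n+h_3}.$$
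The conditions $a\mid n+h_1$ and $e\mid n+h_3$ leave $O(N/(ae))$ values of $n$, and the sum of $1/a$ over $Y_1<a\leq Y_1(1+1/R)$ is at most $1/R$. The same holds for $c$. The changes in $n$ affect two intervals of length $O(N/R)$, and $N/R>q_0$. By the divisor bound, the total change is $O(N^{1+\eps}/(Rq_0))$.

A smooth dyadic partition leaves $O((\log N)^3)$ sums as in Lemma \ref{bilinear}, with $P=R$, $N/R\ll X\ll N$ and $A,C\leq X^{1/2}$. If $AC\leq N/(R^2q_0)$, then \eqref{easy} and partial summation give the admissible bound $N^\eps(RAC+Nq_0^{-2})$. Otherwise Lemma \ref{bilinear} gives
$$\ll R^{11}N^\eps\bigl((Nq_0)^{1/2}+Nq_0^{-3/2}\bigr)\ll\frac{N^{1+\eps}}{q_0}R^{11}N^{-\eta/2}=\frac{N^{1+\eps}}{Rq_0}.$$
This proves \eqref{goal} and the theorem.

\section{Proof of Corollary \ref{cor1}}

The function $\varrho$ is multiplicative in its three variables. Write it as the Dirichlet convolution of $(a_1a_2a_3)^{-1}$ with a multiplicative function $\varphi$. By \eqref{rhobound} we have $\varphi(p^{\nu_1},p^{\nu_2},p^{\nu_3})\ll p^{-\nu_1-\nu_2-\nu_3}$, and this value vanishes if $\nu_1+\nu_2+\nu_3=1$. Hence $\sum_{\mathbf b}|\varphi(\mathbf b)|(b_1b_2b_3)^{1/4}$ converges, and $\sum_{\mathbf b}\varphi(\mathbf b)=\mathfrak S$. Since $\sum_{a\leq Y/b}1/a=\log Y+O(\log2b)$ for all $b,Y\geq1$, we obtain
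\begin{equation}\label{main}
\sum_{a_i\leq Y_i}\varrho(a_1,a_2,a_3)=\mathfrak S\prod_{i=1}^3\log Y_i+O((\log N)^2)\qquad(1\leq Y_i\leq N).
\end{equation}

Fix a small $\eta>0$ and put
$$T_i=\tau(n+h_i;N^{1/2-\eta}),\qquad t_i=\tau(n+h_i;N^{1/3-\eta}).$$
For $n>N^{1-2\eta}$ we have $\tau(n+h_i)\geq2T_i$. Since $T_i\geq t_i$, it follows that
$$D(N)\geq8\sum_{n\leq N}\Bigl(T_1T_2T_3-\prod_{i=1}^3(T_i-t_i)\Bigr)+O(N^{1-\eta}).$$
The bracket is a signed sum of seven products, each of which contains some $t_i$. After a permutation of the shifts, each product is evaluated by Theorem \ref{thm2} and \eqref{main}. This gives
$$D(N)\geq8\Bigl(\Bigl(\frac12-\eta\Bigr)^3-\frac1{6^3}\Bigr)\mathfrak SN(\log N)^3+O(N(\log N)^2).$$
Letting $N\to\infty$ and then $\eta\to0$ proves the corollary.

\section{Proof of Theorem \ref{thm3}}

Write $\nu\in K_\infty$ as $\nu=n(\nu)+h(\nu)\theta+j(\nu)\theta^2$ with real coordinates, and put $d\nu=dn\,dh\,dj$. The lattice $\mathcal O$ is self-dual for the pairing $j(xy)$, and $j(x)=\Tr(\lambda x)$ for some $\lambda\in K^\times$.

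\begin{lemma}\label{delta} Let $N^{1/3}\leq H\leq N^{3/5}$ and $N^{2/5}\ll A\ll N^{1/2}$. Let $w$ be a smooth function with bounded derivatives, supported in a fixed compact subset of $K_\infty^\times\times(0,\infty)$. Let $W_0$ be a fixed smooth compactly supported function with $\int W_0=0$. Let $\phi$ be a function on $\mathcal O^2$ that is periodic modulo $L$ and satisfies $|\phi|\leq1$. Then
\begin{multline*}
\mathcal S:=\sum_{\substack{\alpha,\beta\in\mathcal O\\ j(\alpha\beta)=0}}\phi(\alpha,\beta)\,w\Bigl(\frac\alpha A,\frac{n(\alpha\beta)}N\Bigr)W_0\Bigl(\frac{h(\alpha\beta)}H\Bigr)\\
\ll L^{O(1)}N^\eps\bigl(N^{3/2}H^{-1/2}+NH^{1/2}\bigr),
\end{multline*}
where the exponent of $L$ is absolute.
\end{lemma}

\textbf{Proof.} We may assume $L\leq N^{1/100}$, since otherwise the claim is trivial. We write $x\lesssim y$ for $x\ll L^{O(1)}N^\eps y$, and put $Q=H^{1/2}$ and $Z=N/H$.

\emph{The delta symbol.} Let $\omega$ be smooth and supported in $[Q,2Q]$, with $\omega^{(k)}\ll_k Q^{-1-k}$ and $\sum_m\omega(m)=1$. As in \cite{DFI}, for $j\in\Z$ we have
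$$\one_{j=0}=\sum_{m\mid j}\bigl(\omega(m)-\omega(|j|/m)\bigr).$$
We multiply by a smooth cutoff to $|j|\leq H$ that equals 1 at $j=0$, and insert $\one_{m\mid j}=m^{-1}\sum_{qr=m}c_q(j)$, where $c_q$ is the Ramanujan sum. This gives
$$\one_{j=0}=\sum_{qr\leq2Q}\frac{c_q(j)}{J}U_{qr}\Bigl(\frac jJ\Bigr),\qquad J=qrQ\leq2H.$$
The functions $U_{qr}$ are supported in $[-2,2]$ and have uniformly bounded derivatives. Poisson summation in $\alpha,\beta$ modulo $\tilde q=qL$ now yields
\begin{equation}\label{poisson}
\mathcal S=\sum_{qr\leq2Q}\frac1{J\tilde q^{\,6}}\sum_{\alpha',\beta'\in\mathcal O}S_q(\alpha',\beta')\,I(\alpha',\beta').
\end{equation}
Here
$$S_q(\alpha',\beta')=\sum_{\alpha,\beta\ ({\rm mod}\ \tilde q)}\phi(\alpha,\beta)\,c_q(j(\alpha\beta))\,e\Bigl(\frac{j(\alpha\beta'+\alpha'\beta)}{\tilde q}\Bigr),$$
and, after the substitution $\alpha=At$, $\beta=\nu/\alpha$,
\begin{multline*}
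I(\alpha',\beta')=\iint w\Bigl(t,\frac{n(\nu)}N\Bigr)W_0\Bigl(\frac{h(\nu)}H\Bigr)U_{qr}\Bigl(\frac{j(\nu)}J\Bigr)\\
\times e\Bigl(-\frac1{\tilde q}\,j\Bigl(At\beta'+\frac{\alpha'\nu}{At}\Bigr)\Bigr)\frac{dt\,d\nu}{|\Nm t|}.
\end{multline*}
We have $I(0,0)=0$ because $\int W_0=0$. By partial integration we may assume $|\alpha'|,|\beta'|\leq N^{10}$. Put $\mu=\alpha'\beta'$.

\emph{The character sum.} Write $q=q_1q_2$ with $q_1\mid L^\infty$ and $(q_2,L)=1$, and factor $S_q$ by the Chinese remainder theorem. The factor modulo $q_2$ equals $q_2^3c_{q_2}(j(\mu))$. In the factor modulo $q_1L$ we open the Ramanujan sum as a sum over $c$ coprime to $q_1$. The sum over $\beta$ then vanishes unless $cL\alpha+\alpha'\equiv0$ modulo $q_1$, which leaves at most $L^6$ values of $\alpha$. Hence
\begin{equation}\label{charsum}
|S_q(\alpha',\beta')|\leq L^9q^3\,q_1\,(q_2,j(\mu)).
\end{equation}

\emph{The integral.} Put $E=N^\eps$. We carry out the $t$-integral one place $v$ at a time. Up to sign, the phase at $v$ is the trace of $X_vt_v+Y_v/t_v$, where
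$$X=\lambda A\beta'/\tilde q,\qquad Y=\lambda\alpha'\nu/(A\tilde q).$$
On the support we have $\nu=n(\nu)(1+O(1/Z))$. So the size of $Y_v$ does not depend on $\nu$, and $\nu^{1/2}$ is well defined.

If $|X_v|+|Y_v|\ll E$, we regard the exponential as part of the weight. In this case $|\mu_v|\lesssim q^2/N$. Otherwise the integral is negligible unless $|X_v|\asymp|Y_v|$. In that case the only possible critical points are $t_v=\pm(Y_v/X_v)^{1/2}$, and they are non-degenerate. By stationary phase \cite[\S7.7]{Ho}, each contributes
$$|X_vY_v|^{-[K_v:\R]/4}\,e\bigl(\pm2\Tr_{K_v/\R}(X_vY_v)^{1/2}\bigr)$$
times a non-oscillating weight.

In particular, the terms in which exactly one of $\alpha',\beta'$ vanishes are negligible, since both $A/\tilde q$ and $N/(A\tilde q)$ exceed $N^{1/20}$. For $\mu\neq0$ we find that $I$ is, up to a negligible error, a sum of $O(1)$ terms
\begin{equation}\label{afterphase}
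\Bigl(\frac{q^2}N\Bigr)^{3/4}|\Nm\mu|^{-1/4}\int G(\nu)W_0\Bigl(\frac{h(\nu)}H\Bigr)U_{qr}\Bigl(\frac{j(\nu)}J\Bigr)e(\Psi(\nu))\,d\nu,
\end{equation}
where $\Psi(\nu)=2j(\zeta\nu^{1/2})/\tilde q$. The element $\zeta\in K_\infty$ satisfies $\zeta_v=0$ at the places of the first kind and $\zeta_v^2=\mu_v$ at the others. The weight $G$ is supported on $n(\nu)\asymp N$, and its derivatives of order $k$ are $\ll_k(LE)^{O(1)}(E/N)^k$. Trivial estimation gives
\begin{equation}\label{size}
I(\alpha',\beta')\lesssim NHJ\,(q^2/N)^{3/4}\,|\Nm\mu|^{-1/4}.
\end{equation}

Next we locate $\mu$. Let $\ell_0=N$, $\ell_1=H$ and $\ell_2=J$. The $k$-th derivative of $\Psi$ in the direction $\theta^i$ is a non-zero constant times
$$\tilde q^{-1}j(\zeta\theta^{ik}\nu^{1/2-k})=\tilde q^{-1}n(\nu)^{1/2-k}\bigl(j(\zeta\theta^{ik})+O(|\zeta|/Z)\bigr).$$
Suppose that the inequality
\begin{equation}\label{locate}
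|j(\zeta\theta^i)|\leq E^2\bigl(|\zeta|/Z+\tilde qN^{1/2}/\ell_i\bigr)
\end{equation}
fails for some $i\in\{0,1,2\}$. In that direction we then have $|\Psi'|\gg E^2/\ell_i$ and $\Psi^{(k)}\ll_k|\Psi'|\ell_i^{1-k}$. Repeated partial integration shows that \eqref{afterphase} is negligible.

We may thus assume \eqref{locate} for all three $i$. The forms $j(\zeta\theta^i)$ are coordinates on $K_\infty$, and $E^2/Z=o(1)$. Therefore
$$|\zeta|\lesssim qN^{1/2}/J=Z^{1/2}/r.$$
Write $\zeta=u+v\theta+z\theta^2$. Then $z=j(\zeta)$ and $v=j(\zeta\theta)+O(|z|)$, and the case $i=0$ of \eqref{locate} gives $|z|\lesssim Z^{-1/2}$. Since $|\mu-\zeta^2|\lesssim q^2/N\ll 1/(Zr^2)$, we conclude that
\begin{equation}\label{nearcone}
|\mu|\lesssim Z/r^2,\qquad|\mu-(u+v\theta)^2|\lesssim1,\qquad|v|\lesssim1+qN^{1/2}/H.
\end{equation}
If $j(\mu)=0$, the second condition forces $|v|\lesssim1$, because $j((u+v\theta)^2)=v^2$.

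\emph{Summation.} Each $\mu\neq0$ arises from $O(N^\eps)$ pairs $(\alpha',\beta')$. Fix $r$ and a dyadic range $q\asymp Q'\ll Q$. The sum of $q_1(q_2,j(\mu))$ over this range is $O(N^\eps Q')$ if $j(\mu)\neq0$, and $O(Q'^2)$ otherwise. We insert \eqref{charsum} and \eqref{size} in \eqref{poisson}, and apply Lemma \ref{cone} to \eqref{nearcone}. The range contributes
\begin{align*}
&\lesssim\frac{N^{1/4}H}{Q'^{3/2}}\Bigl(\frac Z{r^2}\Bigr)^{3/4}\Bigl(Q'\Bigl(1+\frac{Q'N^{1/2}}H\Bigr)+Q'^2\Bigr)\\
&\ll\frac{NH^{1/4}Q'^{1/2}}{r^{3/2}}\Bigl(\frac{N^{1/2}}H+1\Bigr).
\end{align*}
Summing over $r$ and over dyadic $Q'\ll H^{1/2}$ proves the lemma. \qed\\

Let $S(H)$ be the sum in Theorem \ref{thm3}. We evaluate it directly for large $H$, and then descend by means of Lemma \ref{delta}. We may assume that $\eta$ is small. Fix a smooth function $v$ with $v(x)=2$ for $x\leq1/2$ and $v(x)+v(1/x)=2$.

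First let $N^{3/5}\leq H\leq N^{1-\eta}$. We have $\tau(F)=\sum_{d\mid F}v(d/F^{1/2})$ and $F(n,h)=n^3(1+O(H/N))$. So we may replace $F^{1/2}$ by $n^{3/2}$ at a total cost of $O(N^\eps H^2)$.

With $\nu=n+h\theta$, the condition $d\mid\Nm\nu$ is equivalent to $d\mid\Nm((d,\nu))$. M\"obius inversion on ideals therefore gives
$$\one_{d\mid F(n,h)}=\sum_{\mathfrak b\mid d}\kappa_d(\mathfrak b)\one_{\Lambda(\mathfrak b)}(n,h),$$
where $\kappa_d(\mathfrak b)\ll d^\eps$, and $\kappa_d(\mathfrak b)=0$ unless $d\mid\Nm\mathfrak b$. Each $\mathfrak b$ thus occurs for $O(N^\eps)$ values of $d$. Lemma \ref{typeI} with $D=N^{3/2+\eps}$ yields
\begin{multline*}
S(H)=\iint V\Bigl(\frac xN\Bigr)W\Bigl(\frac yH\Bigr)\sum_d\frac{\rho_F(d)}{d^2}v\Bigl(\frac d{x^{3/2}}\Bigr)dx\,dy\\
+O\bigl(N^\eps(H^2+N^{5/4}H^{1/2})\bigr).
\end{multline*}

If $p$ has $n_p$ prime factors of degree one in $K$, then $\rho_F(p)=pn_p+O(1)$. The polynomial $F(x,1)$ has $O(1)$ roots modulo each prime power. Sorting the zeros of $F$ by the power of $p$ dividing both coordinates gives $\rho_F(p^k)\ll p^{4k/3}$. So the series \eqref{laurent} is $\zeta_K(1+s)$ times an Euler product that converges absolutely for $\Re s>-1/6$ and is positive at $s=0$. The Mellin transform of $v$ is $2/s+O(|s|)$ near $0$. A contour shift shows that the $d$-sum equals $3r_{-1}\log x+2r_0+O(N^{-1/5})$. This proves the theorem for $H\geq N^{3/5}$.

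Now let $N^{1/3+\eta}\leq H\leq N^{3/5}$. The function $W_0(y)=W(y)-\frac12W(y/2)$ has integral zero. We claim that
\begin{equation}\label{descent}
\sum_{n,h}V\Bigl(\frac nN\Bigr)W_0\Bigl(\frac hH\Bigr)\tau(F(n,h))\ll HN^{1-\delta}
\end{equation}
for some $\delta>0$. The left side is $S(H)-\frac12S(2H)$. So \eqref{descent} says that $S(H)/H$ changes by $O(N^{1-\delta})$ when $H$ is doubled, and $O(\log N)$ doublings reduce the theorem to the case already proved.

To prove \eqref{descent}, let $\tau_K$ be the divisor function on ideals, and define $\kappa$ by
$$\tau(\Nm\mathfrak n)=\sum_{\mathfrak d\mid\mathfrak n}\kappa(\mathfrak d)\tau_K(\mathfrak n/\mathfrak d).$$
Then $\kappa(\mathfrak d)\ll(\Nm\mathfrak d)^\eps$, and $\kappa$ factors over the rational primes. It vanishes on positive powers of a prime ideal of degree one.

Let $g=(n,h)$, and let $\Delta_\theta$ be the discriminant of $\theta$. If $p\nmid g\Delta_\theta$, then at most one prime above $p$ divides $\nu$, and it has degree one. Hence $\mathfrak d\mid\nu$ and $\kappa(\mathfrak d)\neq0$ imply $\Nm\mathfrak d\mid(g\Delta_\theta)^\infty$.

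Let $R$ be a small power of $N$. We count the pairs $(n,h)$ for which such a $\mathfrak d$ has norm exceeding $R$. There are $O(NHR^{-1/6})$ pairs with $g>R^{1/6}$. For the others, $F(n/g,h/g)$ has a divisor $e\mid(g\Delta_\theta)^\infty$ with $R^{1/2}<e\leq R$. There are $O(N^\eps)$ such $e$ for each $g$. As $F$ is monic, $e$ is coprime to $h/g$, so $n/g$ lies in $O(N^\eps)$ classes modulo $e$ once $h$ is given. Altogether, the terms with $\Nm\mathfrak d>R$ contribute $O(N^{1+\eps}HR^{-1/6})$ to \eqref{descent}.

For each of the $O(R)$ remaining $\mathfrak d$ we write
$$\tau_K(\nu/\mathfrak d)=\sum_{\mathfrak a\mathfrak d\mid\nu}v\Bigl(\Nm\mathfrak a\cdot\Bigl(\frac{\Nm\mathfrak d}{n^3}\Bigr)^{1/2}\Bigr)+O(N^{\eps-1}H).$$
We split the sum smoothly into dyadic ranges $\Nm\mathfrak a\asymp D\ll N^{3/2}$. If $D\leq N^{6/5}$, we apply Lemma \ref{typeI}. Its main terms vanish, and the range contributes $O(HN^{14/15+\eps})$.

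If $D>N^{6/5}$, we split $\mathfrak a$ into ideal classes and write $\mathfrak a=\alpha\mathfrak c^{-1}$, with $\mathfrak c$ from a fixed finite set. Then $\nu=\alpha\beta$ with $\alpha\in\mathfrak c$ and $\beta\in\mathfrak d\mathfrak c^{-1}$. By Dirichlet's unit theorem, a smooth partition of unity for the action of the units turns the sum over $\mathfrak a$ into a sum over $\alpha$. The new weight is supported where all conjugates of $\alpha$ have size $A=D^{1/3}$.

The condition $\nu\in\Z+\Z\theta$ means that $\nu\in\mathcal O$ and $j(\nu)=0$. Multiplying $\alpha$ and $\beta$ by a fixed integer puts both in $\mathcal O$. All the integrality conditions then become congruence conditions modulo an integer $L\ll R$, and Lemma \ref{delta} applies.

Collecting the estimates, the left side of \eqref{descent} is
$$\ll N^{1+\eps}H\Bigl(R^{-1/6}+R^{O(1)}\Bigl(N^{-1/15}+\frac{N^{1/2}}{H^{3/2}}\Bigr)\Bigr).$$
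Here $N^{1/2}H^{-3/2}\leq N^{-3\eta/2}$. Taking $R=N^{c\eta}$ with a small absolute constant $c>0$ gives \eqref{descent}, and the theorem follows.

\end{document}
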